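\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\HBO}{H_{\rm BO}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\sprod}[2]{\langle #1,#2\rangle}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dive}{\operatorname{div}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}

\title{The Quantum Correction for the Strong-Coupling Polaron\\ in Electromagnetic Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
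\maketitle

\begin{abstract}
The ground state energy of a Fr\"ohlich polaron in external electromagnetic fields, scaled with the coupling constant $\alpha$, is determined up to an error $O(\alpha^{-2/3})$. It is the infimum of the Pekar energy plus the zero-point energy of the phonons. The potentials may be singular, and minimizers of the Pekar functional need not be unique, non-degenerate, or even exist. As a corollary, the error $O(\alpha^{9/5})$ in the theorem of Griesemer and Wellig is replaced by an explicit negative constant plus $o(1)$. The remainder estimate is new also in the absence of external fields.
\end{abstract}

\section{Introduction}

This paper determines the ground state energy $E(A,V,\alpha)$ of a Fr\"ohlich polaron in external fields, at large coupling $\alpha$, up to an error that tends to zero. The vector and scalar potentials are scaled as $A_\alpha(x)=\alpha A(\alpha x)$ and $V_\alpha(x)=\alpha^2V(\alpha x)$, so that they compete with the self-trapping of the electron. We identify the term of order one that follows the Pekar energy, for the whole class of potentials treated by Griesemer and Wellig \cite{GW}.

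Let $D_A=-i\nabla+A$, and let $E_P(A,V)$ be the infimum of the Pekar functional
\begin{equation}\label{pekar}
 \EE(f)=\int |D_Af|^2+V|f|^2\,dx-\iint\frac{|f(x)|^2|f(y)|^2}{|x-y|}\,dxdy
\end{equation}
over normalized $f$. Without external fields, Donsker and Varadhan \cite{DV} proved that $\alpha^{-2}E(0,0,\alpha)\to E_P(0,0)$, and Lieb and Thomas \cite{LT} gave an error bound. The main theorem of \cite{GW} extends this bound to external fields: for large $\alpha$,
\begin{equation}\label{GW}
 \alpha^2E_P(A,V)\ \geq\ E(A_\alpha,V_\alpha,\alpha)\ \geq\ \alpha^2E_P(A,V)-C\alpha^{9/5}.
\end{equation}
Versions for several polarons are given in \cite{Wellig,AH}. We know of no improvement of \eqref{GW} for external fields on $\R^3$.

The next term has been found in other settings. Frank and Seiringer \cite{FS} obtained it for a polaron confined to a bounded domain, assuming a unique and non-degenerate Pekar minimizer, and Brooks and Mitrouskas \cite{BM} continued that expansion to all orders. The torus is treated in \cite{FeS}. On $\R^3$ with $A=V=0$, Brooks and Seiringer \cite{BS} proved the two-term lower bound with error $O(\alpha^{-s})$ for every $s<1/29$. Mitrouskas, My\'sliwy and Seiringer \cite{MMS} proved the upper bound with error $O(\alpha^{-s})$ for every $s<1/2$. All these results rest on a complete description of the Pekar minimizers. No such description is available for general fields; see \cite{Ghanta} for symmetry breaking in a radial potential and \cite{GWY} for weak magnetic fields.

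To state our result, let $v(x)=\pi^{-3/2}|x|^{-2}$. For a real polarization field $q\in L^2(\R^3)$ set
\begin{equation}\label{F}
 F(q)=\|q\|^2+\inf\sigma\big(D_A^2+V-2\,v*q\big).
\end{equation}
Then $\inf F=E_P(A,V)$. We show that $F$ is smooth near the set $\MM$ of fields whose energy is within a fixed $\eps_0>0$ of this infimum. Its Hessian there is $2(1-K_q)$, where $K_q\geq0$ is of trace class. The zero-point energy of the field $q$ is
\begin{equation}\label{Z}
 Z(q)=\tfrac12\Tr\Big(\sqrt{(1-K_q)_+}-1\Big).
\end{equation}
The main result, Theorem~\ref{main}, is that
\begin{equation}\label{main1}
 E(A_\alpha,V_\alpha,\alpha)=\inf_{q\in\MM}\big\{\alpha^2F(q)+Z(q)\big\}+O(\alpha^{-2/3})
\end{equation}
under the hypotheses of \cite{GW} and no others. It follows that
\begin{equation}\label{main2}
 E(A_\alpha,V_\alpha,\alpha)=\alpha^2E_P(A,V)+Z_*(A,V)+o(1),
\end{equation}
where $Z_*(A,V)<0$ is the smallest limit of $Z$ along minimizing sequences of $F$. Thus the exponent $9/5$ in \eqref{GW} can be replaced by $0$, and $0$ is optimal for every pair $A,V$. For a constant magnetic field, $Z_*$ is the minimum of $Z$ over the Pekar minimizers. For $A=V=0$ the error in \eqref{main2} is $O(\alpha^{-2/3})$, which improves both \cite{BS} and \cite{MMS}. We do not prove that the exponent $2/3$ is optimal.

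The proof has three main steps. First, the electron has a uniform spectral gap in every field $q\in\MM$; this replaces the usual assumptions on minimizers. Second, the phonon field is localized by estimates that do not depend on the number of modes, so no ultraviolet cutoff has to be quantified. Third, the upper bound is used inside the proof of the lower bound to control the anharmonic terms in directions where the Hessian degenerates.

Several of the tools have earlier sources. The ultraviolet singularity is handled as by Lieb and Yamazaki \cite{LY}, the electron is localized as in \cite{LT}, and the trial state is of the kind used in \cite{FS,MMS}. Logarithmic Sobolev inequalities were applied to semiclassical problems in infinite dimensions by Aida \cite{Aida}. Formula \eqref{main2} is analogous to Melin's inequality \cite{Melin}, and bounding third derivatives by means of positivity is an idea familiar from Fefferman and Phong \cite{FP}.

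\section{The Classical Field}\label{sec:classical}

In this section we study $F$ near its infimum. As in \cite{GW}, we assume that $A\in L^2_{\rm loc}(\R^3;\R^3)$, that $V\in L^1_{\rm loc}(\R^3;\R)$, and that for every $\eps>0$
\begin{equation}\label{V}
 |\sprod{f}{Vf}|\leq\eps\|\nabla f\|^2+C_\eps\|f\|^2,\qquad f\in C_0^\infty(\R^3).
\end{equation}
By the diamagnetic inequality, \eqref{V} also holds with $D_A$ in place of $\nabla$. The form domain of $D_A^2+V$ is $H^1_A=\{f\in L^2: D_Af\in L^2\}$. We write $\|f\|_+^2=\|D_Af\|^2+\|f\|^2$ and denote the dual norm by $\|\cdot\|_-$.

Put $e_P=E_P(A,V)$ and fix a number $b\geq\max\{C_{1/2},e_P\}$. \emph{The positive constants $c,C,\eps_0,\eta_0$ below depend only on $b$.}

Let $\hh=L^2(\R^3;\R)$. For $q\in\hh$ set
$$
 W_q=-2\,v*q,\qquad H_q=D_A^2+V+W_q,\qquad e(q)=\inf\sigma(H_q),
$$
so that $F(q)=\|q\|^2+e(q)$. Convolution with $v$ is the Fourier multiplier $2\sqrt\pi/|k|$. Hence, with $\sigma_f=v*|f|^2$, the double integral in \eqref{pekar} equals $\|\sigma_f\|^2$. For normalized $f\in H^1_A$,
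\begin{equation}\label{square}
 \sprod{f}{H_qf}+\|q\|^2=\EE(f)+\|q-\sigma_f\|^2 .
\end{equation}
In particular $\inf F=e_P$, and the minimizers of $F$ are the fields $\sigma_f$ with $f$ a minimizer of $\EE$. By Hardy's inequality and \eqref{V}, for normalized $f$,
\begin{equation}\label{coercive}
 \|\sigma_f\|^2\leq2\|f\|_+,\qquad \EE(f)\geq\tfrac14\|f\|_+^2-C.
\end{equation}
We set $\MM_\eps=\{q\in\hh: F(q)\leq e_P+\eps\}$. By \eqref{square} and \eqref{coercive}, $\|q\|\leq C$ on $\MM_1$.

We shall measure fields in a norm that is weak enough to accommodate the vacuum fluctuations. Fix a smooth function $\chi$ with $\chi=1$ for $|x|\leq1$ and $\chi=0$ for $|x|\geq2$. Since $\dive(x/|x|^2)=|x|^{-2}$, we have
\begin{equation}\label{decomp}
 v=w_0+\sum_{\ell=1}^3\partial_\ell w_\ell,\qquad w_\ell(x):=\pi^{-3/2}\chi(x)\frac{x_\ell}{|x|^2},
\end{equation}
with a smooth function $w_0$ that vanishes for $|x|\leq 1$. For $\mu=0,\dots,3$,
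\begin{equation}\label{w}
 |w_\mu(x)|\leq C\min\{|x|^{-1},|x|^{-2}\},\qquad|\nabla w_\mu(x)|\leq C|x|^{-2}.
\end{equation}
In particular $w_\mu\in L^2$. We define the norm
$$
 \|q\|_*=\max_{0\leq\mu\leq3}\|w_\mu*q\|_\infty,\qquad\text{so that}\quad\|q\|_*\leq C\|q\|.
$$

\begin{lemma}\label{lm:W}
For $f\in H^1_A$, any (possibly complex) $q\in L^2$, and any orthonormal system $(u_j)$ in $\hh$,
$$
 \|W_qf\|_-\leq C\|q\|_*\|f\|_+,\qquad|\sprod{f}{W_qf}|\leq C\|q\|_*\|f\|\|f\|_+,\qquad\sum_j\|W_{u_j}f\|_-^2\leq C\|f\|_+^2 .
$$
\end{lemma}

\begin{proof}
We have $|\nabla(\bar gf)|\leq|D_Ag||f|+|g||D_Af|$. By \eqref{decomp} and an integration by parts,
$$
 |\sprod{g}{W_qf}|\leq 2\sum_\mu\int|w_\mu*q|\,\big(|g||f|+|D_Ag||f|+|g||D_Af|\big)\,dx .
$$
This gives the first two bounds. It also gives $\|W_qf\|_-\leq C\sum_\mu\|(w_\mu*q)(|f|+|D_Af|)\|$. The third bound follows from this and Bessel's inequality $\sum_j|w_\mu*u_j(x)|^2\leq\|w_\mu\|^2$.
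\end{proof}

In a magnetic field there is no Perron--Frobenius argument for the simplicity of the ground state of $H_q$. Instead we use that $q$ almost minimizes $F$.

\begin{lemma}\label{lm:gap}
There is $\eps_0\in(0,1]$ such that, for all $q\in\MM:=\MM_{\eps_0}$, $e(q)$ is a simple eigenvalue of $H_q$ and the rest of the spectrum lies in $[e(q)+\eps_0,\infty)$.
\end{lemma}

\begin{proof}
Let $e_0=\inf\sigma(D_A^2+V)$. Apply the IMS formula with the translates of the Dirichlet ground state of a ball of radius $\ell$. It yields normalized functions, each supported in such a ball, for which the expectation of $D_A^2+V$ is at most $e_0+\pi^2\ell^{-2}$ plus an arbitrarily small amount. These functions have $\|\sigma_f\|^2\geq(2\ell)^{-1}$. Choosing $\ell=4\pi^2$ we obtain
\begin{equation}\label{binding}
 e_P\leq e_0-(16\pi^2)^{-1}.
\end{equation}

Let $\eps\leq1$ and $q\in\MM_\eps$, and suppose that the second min-max value of $H_q$ is less than $e(q)+\eps$. Then there are orthonormal $f_1,f_2\in H^1_A$ such that $\sprod{f}{H_qf}\leq e(q)+\eps$ for every normalized $f$ in their span. By \eqref{square} and \eqref{coercive}, each such $f$ satisfies
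$$
 \EE(f)\leq e_P+2\eps,\qquad\|q-\sigma_f\|^2\leq2\eps,\qquad\|f\|_+\leq C.
$$
Let $\rho$ be either $|f_1|^2-|f_2|^2$ or $\bar f_1f_2$. Taking $f=f_1$, $f_2$ and $(f_1+i^kf_2)/\sqrt2$, we find $\|v*\rho\|\leq C\sqrt\eps$, that is, $\|\rho\|_{\dot H^{-1}}\leq C\sqrt\eps$. The Sobolev and diamagnetic inequalities give
$$
 \|\rho\|_{\dot H^{1/2}}\leq C\|\nabla\rho\|_{3/2}\leq C\max_{i,j}\|D_Af_i\|\,\|f_j\|_6\leq C.
$$
By interpolation, $\|\rho\|\leq C\eps^{1/6}$. The pointwise identity
$$
 (|f_1|^2+|f_2|^2)^2=(|f_1|^2-|f_2|^2)^2+4|\bar f_1f_2|^2
$$
now shows that $\||f_1|^2\|\leq C\eps^{1/6}$. By the Hardy--Littlewood--Sobolev and H\"older inequalities,
$$
 \|\sigma_{f_1}\|^2\leq C\||f_1|^2\|_{6/5}^2\leq C\||f_1|^2\|^{2/3}\leq C\eps^{1/9}.
$$
Hence $e_P+2\eps\geq\EE(f_1)\geq e_0-C\eps^{1/9}$. For small $\eps$ this contradicts \eqref{binding}.
\end{proof}

In the next lemma $\|\cdot\|_1$ is the trace norm, and bounded symmetric bilinear forms on $\hh$ are identified with operators.

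\begin{lemma}\label{lm:pert}
There is $\eta_0>0$ such that the following holds for every $q_0\in\MM$ and all $q,q'$ in the ball $\UU(q_0)=\{q\in\hh:\|q-q_0\|_*<\eta_0\}$.
\begin{itemize}
\item[(a)] $e(q)$ is a simple isolated eigenvalue. The normalized eigenvector $\ph_q$ and the reduced resolvent $R_q$ of $H_q-e(q)$ satisfy $\|\ph_q\|_+\leq C$ and $\|R_qf\|_+\leq C\|f\|_-$.
\item[(b)] $e$ is real analytic on $\UU(q_0)$, and $|D^ke(q)[p_1,\dots,p_k]|\leq C\prod_i\|p_i\|_*$ for $1\leq k\leq4$.
\item[(c)] Let $K_q=-\frac12D^2e(q)$ and $\tau_q=\frac16D^3e(q)$. Then $K_q\geq0$ and
$$
 \Tr K_q\leq C,\qquad\|\tau_q(p,\cdot,\cdot)\|_1\leq C\|p\|_*,\qquad\|K_q-K_{q'}\|_1\leq C\|q-q'\|_* .
$$
\end{itemize}
\end{lemma}

\begin{proof}
We have $\|q_0\|\leq C$ and $|e(q_0)|\leq C$. By \eqref{V} and Lemma~\ref{lm:W}, the form of $H_{q_0}-e(q_0)+1$ lies between $c\|\cdot\|_+^2$ and $C\|\cdot\|_+^2$. By Lemma~\ref{lm:gap}, $\|(H_{q_0}-z)^{-1}f\|_+\leq C\|f\|_-$ on the circle $|z-e(q_0)|=\eps_0/2$.

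If $\eta_0$ is small, the Neumann series for $(H_{q_0}+W_p-z)^{-1}$ therefore converges on this circle, uniformly for complex $p$ with $\|p\|_*<2\eta_0$. The circle then encloses exactly one eigenvalue, which is simple, bounded and analytic in $p$ \cite[Ch.~VII]{Kato}. For real $p$ and small $\eta_0$, the min-max principle shows that this eigenvalue is $e(q_0+p)$ and that the gap above it is at least $\eps_0/2$. This proves (a). Part (b) follows from Cauchy's estimates and polarization.

Write $\ph=\ph_q$, $\phi_p=R_qW_p\ph$ and $\widetilde W_p=W_p-\sprod{\ph}{W_p\ph}$. The Rayleigh--Schr\"odinger formulas read
\begin{equation}\label{RS}
 \sprod{p}{K_qp}=\sprod{W_p\ph}{R_qW_p\ph},\qquad\tau_q(p,p,p)=\sprod{\phi_p}{\widetilde W_p\phi_p}.
\end{equation}
Thus $0\leq\sprod{u}{K_qu}\leq C\|W_u\ph\|_-^2$, and $\Tr K_q\leq C$ by Lemma~\ref{lm:W}. Moreover
$$
 3\tau_q(p,u,u)=\sprod{\phi_u}{\widetilde W_p\phi_u}+2\operatorname{Re}\sprod{\phi_p}{\widetilde W_u\phi_u}.
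$$
Since $\|\phi_u\|_+\leq C\|W_u\ph\|_-$ and $\|\phi_p\|_+\leq C\|p\|_*$, it follows that
$$
 |\tau_q(p,u,u)|\leq C\|p\|_*\|W_u\ph\|_-^2+C\|W_u\phi_p\|_-\|W_u\ph\|_- .
$$
By Lemma~\ref{lm:W}, the sum of the right side over any orthonormal system is at most $C\|p\|_*$. This is the second bound in (c). The third follows by integrating $DK_q[p]=-3\tau_q(p,\cdot,\cdot)$ along the segment from $q'$ to $q$.
\end{proof}

Formula \eqref{Z} now defines $Z$ on each ball $\UU(q_0)$. For $\kappa\geq0$ we have
$$
 \tfrac12\min\{\kappa,1\}\leq1-\sqrt{(1-\kappa)_+}\leq\kappa ,
$$
so $-C\leq Z\leq0$ on these balls.

\begin{lemma}\label{lm:Z}
For $q,q'\in\MM$ we have $Z(q)\leq-c$ and $|Z(q)-Z(q')|\leq C\|q-q'\|^{1/2}$.
\end{lemma}

\begin{proof}
For the first claim it suffices to show that $\Tr K_q\geq c$. Let $f_k=e^{ikx}\ph_q$. The expectation of $H_q-e(q)$ in $f_k$ is $|k|^2$ plus a term linear in $k$. That term vanishes, because the expectation is non-negative for all $k$. By Cauchy--Schwarz,
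$$
 \big(1-|\sprod{\ph_q}{f_k}|^2\big)^2\leq|k|^2\sprod{f_k}{R_qf_k}.
$$
Also $|\sprod{\ph_q}{f_k}|\leq2\|D_A\ph_q\|/|k|\leq\frac12$ for $|k|\geq C$. Computing the trace from \eqref{RS} in momentum space, we obtain
$$
 \Tr K_q=\frac{2}{\pi^2}\int\sprod{f_k}{R_qf_k}\frac{dk}{|k|^2}\geq c.
$$

Since $Z$ is bounded, it suffices to prove the second claim for $q'\in\UU(q)$. The decreasingly ordered eigenvalues satisfy $\sum_j|\kappa_j-\kappa_j'|\leq\|K_q-K_{q'}\|_1\leq C\|q-q'\|$, by Lidskii's inequality. The function $\sqrt{(1-\kappa)_+}$ is Lipschitz on $[0,\frac12]$ and $\frac12$-H\"older on $[0,\infty)$. At most $C$ eigenvalues exceed $\frac12$, so the claim follows.
\end{proof}

\section{The Upper Bound}

Let $\FF$ be the symmetric Fock space over $L^2(\R^3)$, let $N$ be the number operator, and let $v_x=v(\cdot-x)$. The energy $E(A,V,\alpha)$ is the infimum of the quadratic form
$$
 D_A^2+V+N+\sqrt\alpha\,\big(a(v_x)+a^*(v_x)\big)
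$$
over unit vectors in $L^2(\R^3)\otimes\FF$. This is the form of \cite{GW}, written in position space. By \eqref{decomp} and an integration by parts, it is continuous in the form norm of $D_A^2+N+1$. The infimum may therefore be taken over the whole form domain of that operator, or over any dense subspace.

From now on
$$
 h=\alpha^{-2},\qquad r=h^{1/3},
$$
and $h$ is small. The error we aim for is $r^4=h\,\alpha^{-2/3}$. Rescaling lengths by $\alpha$ and changing the sign of the field gives $E(A_\alpha,V_\alpha,\alpha)=\alpha^2E_h$, where $E_h$ is the infimum of
$$
 \HH=D_A^2+V+hN-\sqrt h\,\big(a(v_x)+a^*(v_x)\big).
$$
By \eqref{GW}, $-\infty<E_h\leq e_P$.

Let $X\subset\hh$ be a finite-dimensional subspace. We identify the Fock space over $X+iX$ with $L^2(X)$ in such a way that $\frac{\sqrt h}{2}(a(u)+a^*(u))$ becomes multiplication by $\sprod{u}{q}$. For states $\Psi:X\to L^2(\R^3)$, which have phonons only in $X+iX$,
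\begin{equation}\label{Schr}
 \sprod{\Psi}{\HH\Psi}=\int_X\sprod{\Psi(q)}{H_q\Psi(q)}\,dq+\sprod{\Psi}{\NN\Psi},\qquad\NN=-\frac{h^2}{4}\Delta_q+\|q\|^2-\frac h2\dim X.
\end{equation}

For a positive definite operator $S$ on a Euclidean space with variable $p$, we set
\begin{equation}\label{B}
 \BB_S=-\frac{h^2}{4}\Delta_p+\|Sp\|^2-\frac h2\Tr S,\qquad\sprod{\psi}{\BB_S\psi}=\Big\|\Big(\frac h2\nabla_p+Sp\Big)\psi\Big\|^2 .
\end{equation}
The normalized positive ground state of $\BB_S$ is denoted by $\psi_S$. The measure $\gamma_S=\psi_S^2\,dp$ is the centered Gaussian with covariance $\frac h4S^{-1}$. Finally, $K_q^X$ denotes the compression of $K_q$ to $X$.

\begin{prop}\label{upper}
Let $q_0\in\MM$ and $q\in\UU(q_0)\cap X$, and let $S$ be a symmetric operator on $X$ with $r\leq S\leq1$. Then
$$
 E_h\leq F(q)+h\,\zeta(S,q)+Cr^4,\qquad\zeta(S,q):=\tfrac14\Tr_X\big(S-2+S^{-1}(1-K_q^X)\big).
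$$
The constant does not depend on $X$.
\end{prop}

\begin{proof}
With $\ph$ and $\phi_p$ as in \eqref{RS}, we take
$$
 \Psi(q+p)=f_p\,\psi_S(p),\qquad f_p=\ph-\phi_p,\qquad p\in X.
$$
Define $G\geq0$ on $X$ by $\sprod{p}{Gp}=\|\phi_p\|^2$. Then $\|f_p\|^2=1+\sprod{p}{Gp}$, and $\Tr G\leq C$ by Lemmas~\ref{lm:W} and \ref{lm:pert}(a).

Put $K=K_q^X$, $J=1-S^2$ and $\Sigma=\frac h4S^{-1}$. Then
\begin{align*}
 \NN&=\BB_S+\|q\|^2+2\sprod{q}{p}+\sprod{p}{Jp}+\tfrac h2\Tr(S-1),\\
 \sprod{f_p}{(H_{q+p}-e(q))f_p}&=-\sprod{p}{Kp}+\sprod{\ph}{W_p\ph}+\sprod{\phi_p}{W_p\phi_p}.
\end{align*}
Terms that are odd in $p$ integrate to zero, and \eqref{B} gives $\sprod{\Psi}{\BB_S\Psi}=\frac{h^2}{4}\Tr G$. By Wick's rule,
$$
 \frac{\sprod{\Psi}{\HH\Psi}}{\|\Psi\|^2}=F(q)+\frac h2\Tr(S-1)+\Tr J\Sigma+\frac{\frac{h^2}{4}\Tr G-\Tr K\Sigma+2\Tr J\Sigma G\Sigma}{1+\Tr G\Sigma}.
$$
We have $\|\Sigma\|\leq r^2$, $\|J\|\leq1$ and $\Tr K+\Tr G\leq C$. The last fraction is therefore at most $-\Tr K\Sigma+Cr^4$, which proves the claim.
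\end{proof}

A natural choice for $S$ is
\begin{equation}\label{S}
 S_q=\max\Big\{r,\sqrt{(1-K_q^X)_+}\Big\},\qquad\text{and we put}\quad z_X(q)=\tfrac12\Tr_X(S_q-1).
\end{equation}
Then
\begin{equation}\label{z}
 \zeta(S_q,q)\leq z_X(q),\qquad Z(q)\leq z_X(q).
\end{equation}
The first inequality holds because $1-K_q^X\leq S_q^2$. The second holds because each eigenvalue of $K_q^X$ is at most the corresponding eigenvalue of $K_q$.

Now let $X$ be spanned by $q$ and the first $m$ eigenvectors of $K_q$. The maximum in \eqref{S} alters at most $C$ eigenvalues, each by at most $r$. Hence $\limsup_{m\to\infty}z_X(q)\leq Z(q)+Cr$. Proposition~\ref{upper} and \eqref{z} give
\begin{equation}\label{upper2}
 E_h\leq F(q)+hZ(q)+Cr^4\qquad\text{for all }q\in\MM.
\end{equation}

\section{The Lower Bound}

The main work of the paper is the following converse to \eqref{upper2}.

\begin{prop}\label{lower}
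For $h\leq c$ there is a field $q_*\in\MM$ such that $E_h\geq F(q_*)+hZ(q_*)-Cr^4$.
\end{prop}

The proof is divided into several lemmas. It involves a small number $\eta\in(0,1)$ with $\eta\leq\eta_0/10$, which will be fixed depending only on $b$. Constants $C$ do not depend on $\eta$, while constants $C_\eta$ may. We take $h$ small depending on $b$ and $\eta$, and we set $L=h^{-2}$.

We begin by \emph{eliminating the electron}. On $L^2(X)$ define the Born--Oppenheimer operator
$$
 \HBO=\NN+e(q)=-\frac{h^2}{4}\Delta_q+F(q)-\frac h2\dim X .
$$

\begin{lemma}\label{lm:BO}
There are a ball $B\subset\R^3$ of radius $2L$, a finite-dimensional space $X\subset L^2(B;\R)$, and a normalized $\psi$ in the form domain of $\NN$, such that $\sprod{\psi}{\HBO\psi}\leq E_h+Ch^2$.
\end{lemma}

\begin{proof}
By the IMS formula in $x$, there is a normalized state with energy at most $E_h+h^2+\pi^2L^{-2}$ in which the electron is confined to a ball of radius $L$. Let $B$ be the concentric ball of radius $2L$, and factorize $\FF=\FF(L^2(B))\otimes\FF(L^2(B^c))$.

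For $x$ in the smaller ball, $g_x=1_{B^c}v_x$ satisfies $\|g_x\|^2\leq C/L$. Completing the square gives
$$
 hN_{B^c}-\sqrt h\,\big(a(g_x)+a^*(g_x)\big)\geq-C/L .
$$
The remaining part of $\HH$ has the form $\HH_B\otimes1$, where $\HH_B$ is the restriction of $\HH$ to $L^2(\R^3)\otimes\FF(L^2(B))$. Hence $\inf\HH_B\leq E_h+Ch^2$.

Finite linear combinations of product vectors built from real one-phonon functions in $L^2(B)$ are dense in the form domain of $\HH_B$. So we find $X$ and a normalized $\Psi$ as in \eqref{Schr} with energy at most $E_h+Ch^2$. Put $\psi(q)=\|\Psi(q)\|$. The lemma follows from $H_q\geq e(q)$ and $|\nabla\psi|\leq\|\nabla_q\Psi\|$.
\end{proof}

We fix this space $X$. We have no control over its dimension, and none will be needed, because of the next lemma.

\begin{lemma}\label{lm:gauss}
\begin{itemize}
\item[(a)] If $\xi$ is a centered Gaussian vector in $X$ with covariance at most $1$, then $\E\|\xi\|_*^3\leq C(\log L)^{3/2}$.
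\item[(b)] Let $S\geq\omega>0$, and let $\psi$ be a normalized function in the form domain of $\BB_S$. Then there are random vectors $y,\xi$ such that $\xi$ has law $\gamma_S$, $y+\xi$ has law $|\psi|^2dp$, and
$$
 \omega^2\,\E\|y\|^2\leq\sprod{\psi}{\BB_S\psi}.
$$
\end{itemize}
\end{lemma}

\begin{proof}
(a) We may assume that $B$ is centered at the origin. Consider the Gaussian process $Y_x=w_\mu*\xi(x)$. By \eqref{w}, $\E Y_x^2\leq C$ and
$$
 \E|Y_x-Y_{x'}|^2\leq\|w_\mu(x-\cdot)-w_\mu(x'-\cdot)\|^2\leq C|x-x'|.
$$
Moreover $\E Y_x^2\leq CL^3|x|^{-4}$ for $|x|\geq4L$. For $\eps\leq1$, the family $\{Y_x\}\cup\{0\}$ can therefore be covered by $n(\eps)\leq(CL/\eps)^8$ balls of radius $\eps$ in the $L^2$-metric. Dudley's bound \cite[Theorem~11.17]{LedT} gives
$$
 \E\sup_x|Y_x|\leq C\int_0^C\sqrt{\log n(\eps)}\,d\eps\leq C\sqrt{\log L}.
$$
Since $\|\cdot\|_*\leq C\|\cdot\|$, the bound on the third moment follows by Gaussian concentration.

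(b) Let $\gamma$ be a Gaussian measure with covariance at most $\varsigma^2$, and let $g^2\gamma$ be a probability measure. The logarithmic Sobolev inequality of Gross \cite{Gross} and the transport inequality of Talagrand \cite{Tal} state that
$$
 \int g^2\log g^2\,d\gamma\leq2\varsigma^2\int|\nabla g|^2d\gamma,\qquad \mathcal W_2(g^2\gamma,\gamma)^2\leq2\varsigma^2\int g^2\log g^2\,d\gamma,
$$
where $\mathcal W_2$ is the quadratic Wasserstein distance. Take $\gamma=\gamma_S$, $\varsigma^2=h/(4\omega)$ and $g=|\psi|/\psi_S$. By \eqref{B}, $\frac{h^2}{4}\int|\nabla g|^2d\gamma_S\leq\sprod{\psi}{\BB_S\psi}$. An optimal coupling has the required properties.
\end{proof}

The next step is to \emph{localize the field}. We localize it on the scale $\eta$ in the norm $\|\cdot\|_*$, and on the much finer scale $r$ in a bounded number of directions.

\begin{lemma}\label{lm:loc}
There are $q_0\in\MM\cap X$, a compact convex set $\Omega\subset X$, and a normalized $\psi$ supported in $\Omega$, such that
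\begin{equation}\label{loc1}
 \sprod{\psi}{\HBO\psi}\leq E_h+C_\eta r^4,
\end{equation}
and such that for all $q,q'\in\Omega$
\begin{equation}\label{loc2}
 \|q-q_0\|_*\leq4\eta,\qquad\|K_{q_0}^X(q-q')\|\leq Cr+C\eta\|q-q'\|_* .
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1: fields far from $\MM$.} We claim that every normalized $\psi$ supported at $\|\cdot\|_*$-distance at least $\eta$ from $\MM\cap X$ satisfies
\begin{equation}\label{far}
 \sprod{\psi}{\HBO\psi}\geq e_P+\eps_0/2 .
\end{equation}
Let $y,\xi\in X$, and let $f$ be normalized. The number $\sprod{f}{H_yf}+\|y\|^2$ is bounded below both by $F(y)$ and by $\frac14\|f\|_+^2-C$. By Lemma~\ref{lm:W},
$$
 |\sprod{f}{W_\xi f}|\leq\tfrac14\sqrt h\,\|f\|_+^2+Ch^{-1/2}\|\xi\|_*^2 .
$$
Hence
$$
 \|y\|^2+e(y+\xi)\geq(1-\sqrt h)F(y)-C\sqrt h-Ch^{-1/2}\|\xi\|_*^2 .
$$
Now take $y,\xi$ from Lemma~\ref{lm:gauss}(b) with $S=1$, noting that $\BB_1=\NN$. The expectation of the left side is at most $\sprod{\psi}{\HBO\psi}$. By Lemma~\ref{lm:gauss}(a), $\E\|\xi\|_*^2\leq Ch\log L$. We always have $F(y)\geq e_P$. On the event $\|\xi\|_*<\eta$, whose probability tends to one as $h\to0$, we have $y\notin\MM$ and thus $F(y)>e_P+\eps_0$. This proves \eqref{far}.

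Since $E_h\leq e_P$, Lemma~\ref{lm:BO} and \eqref{far} show in particular that $\MM\cap X$ is not empty.

\emph{Step 2: a net.} Let $q_1,\dots,q_n$ be a maximal family in $\MM\cap X$ with $\|q_i-q_j\|_*>\eta$ for $i\neq j$. We bound $n$ by the argument for the dual Sudakov inequality \cite[Section~3.3]{LedT}.

Let $\gamma$ be the standard Gaussian measure on $X$. By Lemma~\ref{lm:gauss}(a), the symmetric set $Q=\{\|\xi\|_*\leq\theta\}$ has measure at least $\frac12$ for some $\theta=C\sqrt{\log L}$. By symmetry and Jensen's inequality, $\gamma(Q+a)\geq e^{-\|a\|^2/2}\gamma(Q)$. The sets $Q+2\theta\eta^{-1}q_j$ are disjoint, and $\|q_j\|\leq C$. It follows that $\log(n+1)\leq C_\eta\log L$.

\emph{Step 3: a partition of unity.} We use high powers of distance functions, a device known from Lipschitz extension theory; cf.\ \cite{JLS}. Put $d_j(q)=\|q-q_j\|_*/\eta$ and
$$
 g_0=\big(\min_jd_j-2\big)_+,\qquad g_j=(4-d_j)_+\quad(1\leq j\leq n).
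$$
These functions are $C_\eta$-Lipschitz on $X$, and $\max_{j\geq0}g_j\geq1$ everywhere. Let $m=2+\log(n+1)$ and $\chi_j=g_j^m\big(\sum_ig_i^{2m}\big)^{-1/2}$. Then $\sum_j\chi_j^2=1$. By H\"older's inequality,
$$
 \sum_j|\nabla\chi_j|^2\leq C_\eta m^2\,\frac{\sum_jg_j^{2m-2}}{\sum_jg_j^{2m}}\leq C_\eta m^2(n+1)^{1/m}\leq C_\eta(\log L)^2 .
$$
Apply the IMS formula to the function of Lemma~\ref{lm:BO}. For some $j$ we obtain a normalized function, supported in the support of $\chi_j$, with energy at most $E_h+C_\eta h^2(\log L)^2$.

The support of $\chi_0$ has $\|\cdot\|_*$-distance at least $\eta$ from $\MM\cap X$, so \eqref{far} excludes $j=0$. We take $q_0$ to be the selected point $q_j$. The function is then supported in $\{\|q-q_0\|_*\leq4\eta\}$.

\emph{Step 4: fine localization.} Let $P_0$ be the spectral projection of $K_0=K_{q_0}^X$ for the eigenvalues larger than $\eta^2$. Its rank is at most $C\eta^{-2}$. By the IMS formula we may confine $P_0q$ to a ball of radius $r$, centered at some point $a$, at the cost $C_\eta h^2r^{-2}=C_\eta r^4$. This gives \eqref{loc1} with
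$$
 \Omega=\{q\in X:\|q-q_0\|_*\leq4\eta,\ \|P_0q-a\|\leq r\}.
$$
For $p=q-q'$ with $q,q'\in\Omega$, Lemma~\ref{lm:pert}(b) yields
$$
 \|K_0p\|^2\leq C\|P_0p\|^2+\eta^2\sprod{p}{K_0p}\leq Cr^2+C\eta^2\|p\|_*^2 .\qedhere
$$
\end{proof}

Let $q_*$ be a point where $F$ attains its minimum on $\Omega$. We abbreviate
$$
 K=K_{q_*}^X,\qquad\tau=\tau_{q_*},\qquad S=S_{q_*},\qquad z=z_X(q_*).
$$
We also define $\delta\in\R$ and $\lambda\geq r$ by
\begin{equation}\label{delta}
 \delta=F(q_*)+hz-E_h,\qquad\lambda^4=r^4+\max\{\delta,0\}.
\end{equation}
Our goal is to show that $\delta\leq C_\eta r^4$.

Choose an orthonormal basis $(u_i)$ of $X$ with $Ku_i=\kappa_iu_i$ and $\kappa_1\geq\kappa_2\geq\dots$. Then $Su_i=\omega_iu_i$ with $\omega_1\leq\omega_2\leq\dots$. Let $d\leq C$ be the number of eigenvalues $\kappa_i>\frac12$. We call $u_1,\dots,u_d$ the \emph{soft modes} and write $P$ for the projection onto their span. On the range of $1-P$ we have $S^2=1-K\geq\frac12$.

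For $q\in\Omega$ we write
$$
 p=q-q_*=s+t,\qquad s=Pp,\qquad t=(1-P)p .
$$

\begin{lemma}\label{lm:st}
If $\eta\leq c$, then on $\Omega$ we have $\|s\|+\|t\|_*\leq C\eta$ and $\|s\|^4\leq C(r^4+\|t\|_*^3)$.
\end{lemma}

\begin{proof}
We have $\|s\|\leq2\|Kp\|$. By Lemma~\ref{lm:pert}(b), $\|Kp\|\leq C\|p\|_*\leq C\eta$. Together with $\|t\|_*\leq\|p\|_*+C\|s\|$, this gives the first claim.

The same lemma gives $\|(K-K_{q_0}^X)p\|\leq C\eta\|p\|_*$. By \eqref{loc2},
$$
 \|s\|\leq Cr+C\eta\|p\|_*\leq Cr+C\eta\big(\|s\|+\|t\|_*\big).
$$
For small $\eta$ it follows that $\|s\|\leq Cr+\|t\|_*$. Since $\|t\|_*\leq C$, the second claim follows.
\end{proof}

The next lemma takes the place of a non-degeneracy assumption. It says that $F$ cannot have a large cubic term in directions of small frequency. Otherwise a displaced trial state would have energy below $E_h$.

\begin{lemma}\label{lm:soft}
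We have $S^2-(1-K)\leq C\lambda^2P$, and
$$
 |\tau(u_i,u_j,u_k)|\leq C(\lambda+\omega_k)\qquad\text{for }i,j\leq k\leq d.
$$
\end{lemma}

\begin{proof}
Let $p\in X$ with $\|p\|\leq c_0$, where $c_0=c_0(b)$ is so small that $q_*+p\in\UU(q_0)$. We apply Proposition~\ref{upper} at the point $q_*+p$, keeping the operator $S$ fixed. By \eqref{z},
$$
 \zeta(S,q_*+p)\leq z-\frac14\sum_i\omega_i^{-1}\sprod{u_i}{(K_{q_*+p}-K_{q_*})u_i}.
$$
By Lemma~\ref{lm:pert}(c), the terms with $i>d$ sum to $O(\|p\|)$. By Lemma~\ref{lm:pert}(b), each of the remaining $d$ terms is a linear function of $p$ plus $O(\|p\|^2/r)$. Note that
$$
 h\|p\|+h\|p\|^2/r\leq C(r^4+\|p\|^4).
$$
Expanding $F(q_*+p)$ to third order and using \eqref{delta}, we therefore obtain
$$
 0\leq l(p)+\tau(p,p,p)+M(p),\qquad M(p):=\sprod{p}{(1-K)p}+C(\lambda^4+\|p\|^4),
$$
with a linear form $l$. Since $M$ is even, this means that
\begin{equation}\label{odd}
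 |l(p)+\tau(p,p,p)|\leq M(p)\qquad\text{for }\|p\|\leq c_0.
\end{equation}

If $\lambda\leq c_0$, then $M(\lambda u_i)\geq0$ gives $1-\kappa_i\geq-C\lambda^2$. If $\lambda>c_0$, the same bound follows from $\|K\|\leq C$. In view of \eqref{S} and $r\leq\lambda$, this proves the first claim.

For the second claim put $\nu=\lambda+\omega_k$. As $\tau$ is bounded, we may assume $2\nu\leq c_0$. Let $p$ be in the span of $u_1,\dots,u_k$, with $\|p\|=\nu$. Then $\sprod{p}{(1-K)p}\leq\omega_k^2\nu^2\leq\nu^4$. Eliminating $l$ from \eqref{odd} at $p$ and at $2p$, we find
$$
 6|\tau(p,p,p)|\leq M(2p)+2M(p)\leq C\nu^4 .
$$
By homogeneity, $|\tau(p,p,p)|\leq C\nu\|p\|^3$ on this span. Polarization completes the proof.
\end{proof}

Since $S$ commutes with $P$, the operator $\BB_S$ in the variable $p$ splits as $\BB_S=\BB_s+\BB_t$. The two parts are non-negative and act in the variables $s$ and $t$, respectively. We use them to \emph{absorb the cubic terms}.

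\begin{lemma}\label{lm:cubic}
If $\eta\leq c$, then, as quadratic forms on functions supported in $\Omega$,
\begin{align}
 \BB_s+\tau(s,s,s)&\geq-C\big(r^4+\lambda^2\|s\|^2+\|s\|^4\big),\label{c1}\\
 \tfrac12\BB_t+3\tau(s,s,t)+3\tau(s,t,t)&\geq-C\big(r^4+\|s\|^4\big),\label{c2}\\
 \|t\|_*^3&\leq C\eta\,\BB_t+Cr^4.\label{c3}
\end{align}
\end{lemma}

\begin{proof}
Write $s=\sum_{k\leq d}s_ku_k$, and group the monomials of $\tau(s,s,s)$ according to their largest index. By Lemma~\ref{lm:soft},
$$
 \tau(s,s,s)=2\sum_{k\leq d}(\omega_k+\lambda)s_k\beta_k(s),
$$
where the $\beta_k$ are quadratic forms with coefficients bounded by $C$. Let $\beta=\sum_k\beta_ku_k$. Expanding $\|(\frac h2\nabla_s+Ss+\beta)\psi\|^2\geq0$ gives
$$
 \BB_s+2\sprod{Ss}{\beta}\geq\tfrac h2\dive\beta-\|\beta\|^2 .
$$
Hence $\BB_s+\tau(s,s,s)\geq-C(h\|s\|+\|s\|^4+\lambda\|s\|^3)$. Since $h\|s\|\leq r^4+\|s\|^4$, this implies \eqref{c1}.

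The other two inequalities are proved for each fixed $s$. Take a normalized function of $t$ supported in the corresponding slice of $\Omega$, and denote expectations in it by $\langle\cdot\rangle$. Lemma~\ref{lm:gauss}(b), with $\omega^2=\frac12$, represents $t$ as $y+\xi$. Here $\E\|y\|^2\leq2\langle\BB_t\rangle$, and $\xi$ is a centered Gaussian with covariance at most $h$. As $\E\xi=0$,
$$
 3|\E\tau(s,s,t)|=3|\E\tau(s,s,y)|\leq\tfrac18\E\|y\|^2+C\|s\|^4 .
$$
Let $\Gamma$ be the operator of the form $3\tau(s,\cdot,\cdot)$. By Lemmas~\ref{lm:pert}(c) and \ref{lm:st}, $\|\Gamma\|_1\leq C\|s\|\leq C\eta$. Therefore
$$
 3|\E\tau(s,t,t)|\leq2\E\sprod{y}{|\Gamma|y}+2\E\sprod{\xi}{|\Gamma|\xi}\leq C\eta\,\E\|y\|^2+Ch\|s\| .
$$
For small $\eta$ these two estimates give \eqref{c2}.

Finally, $\|t\|_*\leq2\max\{\|y\|_*,\|\xi\|_*\}$, and $\|t\|_*\leq C\eta$ almost surely. So $\|t\|_*^3\leq C\eta\|y\|^2+8\|\xi\|_*^3$. By Lemma~\ref{lm:gauss}(a), $\E\|\xi\|_*^3\leq C(h\log L)^{3/2}\leq Cr^4$. This proves \eqref{c3}.
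\end{proof}

\begin{proof}[\textbf{Proof of Proposition~\ref{lower}}]
Since $\Omega$ is convex and $q_*$ minimizes $F$ on $\Omega$, we have $DF(q_*)[p]\geq0$ whenever $q=q_*+p\in\Omega$. Taylor's formula and Lemmas~\ref{lm:pert}(b), \ref{lm:st} and \ref{lm:soft} give, on $\Omega$,
\begin{align*}
 F(q)-F(q_*)&\geq\sprod{p}{(1-K)p}+\tau(p,p,p)-C\|p\|_*^4\\
 &\geq\|Sp\|^2+\tau(s,s,s)+3\tau(s,s,t)+3\tau(s,t,t)-C\big(\lambda^2\|s\|^2+\|s\|^4+\|t\|_*^3\big).
\end{align*}
By \eqref{B} and \eqref{S},
$$
 \HBO=\BB_s+\BB_t+hz+F(q)-\|Sp\|^2 .
$$
We combine these two relations with \eqref{c1} and \eqref{c2}. On functions supported in $\Omega$,
\begin{align*}
 \HBO-F(q_*)-hz&\geq\tfrac12\BB_t-C\big(r^4+\lambda^2\|s\|^2+\|s\|^4+\|t\|_*^3\big)\\
 &\geq\tfrac12\BB_t-\tfrac12\lambda^4-C\big(r^4+\|t\|_*^3\big)\\
 &\geq\big(\tfrac12-C\eta\big)\BB_t-\tfrac12\lambda^4-Cr^4 .
\end{align*}
In the second line we used $C\lambda^2\|s\|^2\leq\frac12\lambda^4+\frac12C^2\|s\|^4$ and Lemma~\ref{lm:st}. In the third line we used \eqref{c3}.

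We now fix $\eta$ so small that Lemmas~\ref{lm:st} and \ref{lm:cubic} apply and $C\eta\leq\frac12$. Taking the expectation in the function $\psi$ of Lemma~\ref{lm:loc}, we get
$$
 \delta\leq\tfrac12\lambda^4+Cr^4\leq\tfrac12\max\{\delta,0\}+Cr^4 .
$$
Hence $\delta\leq Cr^4$. Since $z\geq Z(q_*)$ by \eqref{z}, this is the asserted inequality. It also shows that $F(q_*)\leq e_P+Ch$, so $q_*\in\MM$ for small $h$.
\end{proof}

\section{The Strong Coupling Limit}

We can now state and prove the precise forms of \eqref{main1} and \eqref{main2}.

\begin{theorem}\label{main}
Let $A\in L^2_{\rm loc}(\R^3;\R^3)$, and let $V\in L^1_{\rm loc}(\R^3;\R)$ satisfy \eqref{V}. There are constants $C$ and $\alpha_0$ such that for all $\alpha\geq\alpha_0$
$$
 \Big|E(A_\alpha,V_\alpha,\alpha)-\inf_{q\in\MM}\big\{\alpha^2F(q)+Z(q)\big\}\Big|\leq C\alpha^{-2/3}.
$$
The constants depend only on an upper bound for $C_{1/2}$ in \eqref{V} and for $E_P(A,V)$.
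\end{theorem}

\begin{proof}
Multiply \eqref{upper2} and the inequality of Proposition~\ref{lower} by $\alpha^2$, and note that $\alpha^2r^4=\alpha^{-2/3}$.
\end{proof}

The infimum of $Z$ over $\MM_\eps$ is monotone in $\eps$, so we may define
$$
 Z_*(A,V)=\lim_{\eps\downarrow0}\ \inf_{q\in\MM_\eps}Z(q).
$$

\begin{theorem}\label{two-term}
Let $A$ and $V$ be as in Theorem~\ref{main}.
\begin{itemize}
\item[(a)] We have $-C\leq Z_*(A,V)\leq-c<0$ and
$$
 \lim_{\alpha\to\infty}\big(E(A_\alpha,V_\alpha,\alpha)-\alpha^2E_P(A,V)\big)=Z_*(A,V).
$$
\item[(b)] Suppose that $\MM_0\neq\emptyset$, and that $F(q)\geq e_P+\theta\dist_{L^2}(q,\MM_0)^2$ on $\MM$ for some $\theta>0$. Then $Z_*(A,V)=\inf_{\MM_0}Z$ and
$$
 E(A_\alpha,V_\alpha,\alpha)=\alpha^2E_P(A,V)+Z_*(A,V)+O(\alpha^{-2/3}).
$$
\item[(c)] If $A=V=0$ and $q_P$ is a minimizer of $F$, then
$$
 E(0,0,\alpha)=\alpha^2E_P(0,0)-\tfrac12\Tr\big(1-\sqrt{1-K_{q_P}}\,\big)+O(\alpha^{-2/3}).
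$$
\end{itemize}
\end{theorem}

\begin{proof}
Let $I_\alpha=\inf_\MM\{\alpha^2(F-e_P)+Z\}$. By Theorem~\ref{main} it suffices to study $I_\alpha$.

(a) The bounds on $Z_*$ follow from Lemma~\ref{lm:Z} and $Z\geq-C$. For $0<\eps\leq\eps_0$,
$$
 \min\Big\{\inf_{\MM_\eps}Z,\ \alpha^2\eps-C\Big\}\leq I_\alpha\leq\alpha^2\eps+\inf_{\MM_\eps}Z .
$$
Letting $\eps\to0$ on the right gives $I_\alpha\leq Z_*$. Letting first $\alpha\to\infty$ and then $\eps\to0$ on the left gives $\liminf I_\alpha\geq Z_*$.

(b) Clearly $I_\alpha\leq\inf_{\MM_0}Z$. Let $q\in\MM$ and $\ell=\dist(q,\MM_0)$. By Lemma~\ref{lm:Z},
$$
 \alpha^2(F(q)-e_P)+Z(q)-\inf_{\MM_0}Z\geq\theta\alpha^2\ell^2-C\ell^{1/2}\geq-C\theta^{-1/3}\alpha^{-2/3}.
$$
Comparison with (a) identifies $Z_*$.

(c) For $A=V=0$, the set $\MM_0$ consists of the translates of one function $q_P$ \cite{Lieb}. Hence $Z$ is constant on $\MM_0$, and $K_{q_P}\leq1$ by minimality. The inequality $F(q)\geq e_P+\theta\dist_{L^2}(q,\MM_0)^2$ holds for some $\theta>0$ by \cite[Lemma~2.7]{FRS}. So (b) applies.
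\end{proof}

\section{Constant and Periodic Fields}

We say that $A,V$ are \emph{periodic up to gauge} if there is a lattice of rank three such that, for each lattice vector $a$, $V(\cdot+a)=V$ and $A(\cdot+a)-A$ is the gradient of a smooth function. The main example is a constant magnetic field of arbitrary strength, $A(x)=B\wedge x/2$ with $V=0$. For this example the existence of Pekar minimizers is known from \cite{GHW}. The next theorem says that those with the lowest zero-point energy determine the second term.

\begin{theorem}\label{periodic}
Suppose that $A,V$ are as in Theorem~\ref{main} and periodic up to gauge. Then $\EE$ has minimizers, and
$$
 E(A_\alpha,V_\alpha,\alpha)=\alpha^2E_P(A,V)+\min_f\,\tfrac12\Tr\big(\sqrt{1-K_{\sigma_f}}-1\big)+o(1),\qquad(\alpha\to\infty),
$$
where the minimum is taken over all normalized minimizers $f$ of $\EE$.
\end{theorem}

\begin{proof}
Choose $q_n\in\MM$ with $F(q_n)\to e_P$ and $Z(q_n)\to Z_*$, and put $\ph_n=\ph_{q_n}$. Let $g$ be a bounded real function with $|\nabla g|\leq1$. By Lemma~\ref{lm:gap} and the IMS formula,
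$$
 \eps_0\big(\|g\ph_n\|^2-\sprod{\ph_n}{g\ph_n}^2\big)\leq\sprod{g\ph_n}{(H_{q_n}-e(q_n))g\ph_n}=\||\nabla g|\ph_n\|^2\leq1 .
$$
Applying this to truncations of the coordinate functions, we see that the variance of the density $|\ph_n|^2$ is bounded uniformly in $n$.

Both $F$ and $Z$ are invariant under lattice translations, so we may assume that $\int|x|^2|\ph_n|^2dx$ is bounded. The functions $|\ph_n|$ are also bounded in $H^1$. Hence a subsequence of them converges in $L^{12/5}$, and along it $\sigma_{\ph_n}$ converges in $L^2$. By \eqref{square},
$$
 \|q_n-\sigma_{\ph_n}\|^2\leq F(q_n)-e_P\to0 .
$$
So this subsequence of $(q_n)$ converges in $L^2$ to some $q$. By continuity, $q\in\MM_0$ and $Z(q)=Z_*$. Since $Z_*\leq\inf_{\MM_0}Z$ by definition, $Z_*=\min_{\MM_0}Z$.

By \eqref{square}, $\ph_q$ minimizes $\EE$, and $\MM_0$ is the set of fields $\sigma_f$ with $f$ a minimizer of $\EE$. On $\MM_0$ we have $K_q\leq1$. The theorem now follows from Theorem~\ref{two-term}(a).
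\end{proof}

\end{document}
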